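\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs,parskip}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Lem}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{As}[Theorem]{Assumption}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Plp}{\mathcal{P}_{\mathrm{LP}}}
\newcommand{\Plpb}{\overline{\mathcal{P}}_{\mathrm{LP}}}
\newcommand{\xlp}{x^\star_{\mathrm{LP}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hi}{\overline{h}}
\newcommand{\lo}{\underline{h}}
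\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\edge}{edge}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[Dimension-Free Contraction for Large Scale MILPs]{Dimension-Free Resource Contraction for Large Scale MILPs, with a Sharp Shapley--Folkman Theorem for Binary Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lagrangian decomposition of a mixed-integer program yields feasible solutions if the shared resources are contracted beforehand. The known contractions grow with the number of coupling constraints or with the diameter of the subsystems. We show that the contraction is governed instead by the \emph{edges} of the subsystems' convex hulls. If each subsystem uses each resource in an on/off fashion, then a universal multiple of the Euclidean length of the longest edge suffices, whatever the internal mixed-integer models and however many variables, subsystems and coupling constraints there are. This is a case of a rounding theorem for arbitrary polytopes, which also gives a dimension-free bound on the duality gap. In particular, if the edges of some $0/1$ polytopes change at most $\Delta$ coordinates, then every point of their Minkowski sum is within $O(\sqrt\Delta)$, in each coordinate, of a sum of vertices. The previous dimension-free bound, due to Nguyen and Vohra, is linear in $\Delta$. We prove that a contraction of order $\sqrt\Delta$ is optimal for every binary subsystem, and we illustrate the results on electric vehicle charging over a network.
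\end{abstract}

\maketitle

\section{Introduction}

This paper is about recovering solutions of the mixed-integer program
\begin{equation}
\left\{
\begin{array}{lll}
\underset{x}{\text{minimize}} & \sum\limits_{i\in I} c_i^\top x_i\\
\text{subject to} & \sum\limits_{i\in I} H_i x_i \preceq b\\
& x_i\in X_i & \forall i\in I
\end{array}
\right.
\tag{$\cP$}
\end{equation}
from its Lagrangian dual. As in \cite{VMGMM}, $b\in\R^m$ is the \emph{resource vector} and the non-empty, compact, mixed-integer polyhedral sets $X_i$ are the \emph{subsystems}. The only property of $X_i$ that we use is that $Q_i=\conv(X_i)$ is a polytope with vertices in $X_i$.

Putting prices on the resources splits $\cP$ into $|I|$ small problems, whose solutions need not respect the coupling constraints. Vujanic, Mohajerin Esfahani, Goulart, Mari\'ethoz and Morari \cite{VMGMM} remedied this by computing the prices for a contracted resource vector. Each resource is reduced by $m$ times the largest amount by which one subsystem can vary its use of it.

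The size of the contraction decides whether the contracted problem is feasible at all, and how much performance is lost. In scheduling, $m$ is the number of time slots times the number of monitored network elements, so a longer horizon or a finer network model can make the method inapplicable. This raises the question of how much contraction is really needed. We show that it can be read off the elementary moves of a single subsystem, that is, the edges of $Q_i$, and that no assumption such as $|I|\gg m$ is required.

\textbf{Literature.} Bounds on the duality gap of $\cP$ go back to the Shapley--Folkman theorem \cite{Starr,AE}. The contraction of \cite{VMGMM} was made less conservative in \cite{FMP,CNN}, and other recovery schemes are given in \cite{DA} and, for $M$-convex subsystems, in \cite{MC}. Their worst-case guarantees remain proportional to $m$.

Two routes to bounds without $m$ are available. The first is the Koml\'os conjecture, recently proved by Guo, Fang and Lu \cite{GFL1} and made algorithmic in \cite{GFL2,Li,AS}. With the reduction in \cite{BDGL}, it bounds the rounding error by the Euclidean \emph{diameter} of the sets $H_iX_i$. For a load that runs in half of $N$ time slots, this is still of order $\sqrt N$. More can be said when two feasible points differ by short moves that can be signed independently \cite{Ercan}, but general subsystems have no such structure. Earlier discrepancy methods for rounding inside polytopes lose logarithmic factors \cite{BN,Bansal}.

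The second route, and the result closest to ours, is due to Nguyen and Vohra \cite{NV}. They proved a Shapley--Folkman theorem for $0/1$ polytopes whose edges change at most $\Delta$ coordinates, with an error in each coordinate that is linear in $\Delta$. They used it to obtain approximate competitive equilibria for indivisible goods. For segments their theorem is a form of the Beck--Fiala bound \cite{BF}, which the Koml\'os theorem improves to $O(\sqrt\Delta)$. That improvement does not extend to polytopes through the diameter, which can be arbitrarily large for fixed $\Delta$.

\textbf{Current Contribution.}
\begin{itemize}
\item We define the \emph{granularity} $\ell$ of a subsystem. It never exceeds the diameter, and for on/off resource usage it equals the Euclidean length of the longest edge. We prove that any point of the convexified problem can be rounded, at no extra cost, with an error of at most $400\,\ell$ in every coupling constraint (Theorem~\ref{thm:main}).
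\item This improves the bound of Nguyen and Vohra to the optimal order $\sqrt\Delta$ (Corollary~\ref{cor:SF}).
\item We deduce feasibility and performance guarantees for $\cP$ that do not involve $m$, $|I|$ or the dimension of the subsystems (Theorems~\ref{thm:feas} and~\ref{thm:perf}).
\item We determine the optimal contraction of \emph{every} binary subsystem with unit resource usage, up to a universal factor (Theorem~\ref{thm:lower}).
\end{itemize}
Our proof follows the architecture of the algorithm in \cite{GFL2}. From there we take the freezing of large rows, the removal of dominant entries, the use of a weighted Gram matrix with a reserve term to count nearly tight rows, and the curvature estimate for that matrix. The concave row energies and the trace argument that produces a direction appear in \cite{BJ,GK}. The new ingredient is a noncommutative form of the Gram matrix. It acts on tuples of symmetric matrices, and it measures rows by leverage scores on the current face instead of by their entries. This yields a potential that cannot increase when the walk enters an arbitrary smaller face. The proof is self-contained.

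\textbf{Structure of the Paper.} Section~\ref{sec:dual} states the rounding theorem and its consequences for the solutions of the dual. Section~\ref{sec:method} turns it into a solution method and shows that the guarantees are tight. Section~\ref{sec:example} treats electric vehicle charging, and Section~\ref{sec:conclusion} concludes. The longer proofs are in the Appendix.

\textbf{Notation.} The optimal value of a problem $\mathcal Q$ is $J^\star_{\mathcal Q}$. The symbol $\preceq$ is the component-wise order, $\one$ is the all-ones vector, $\mathbf e_k$ is the $k$-th unit vector, and $H^k$ is the $k$-th row of $H$. A polytope counts as one of its own faces. For a non-empty face $F$ we write $L_F=\mathrm{span}(F-F)$. An \emph{edge vector} is the difference of two adjacent vertices. We let $\edge(H,Q)$ be the maximum of $\|He\|_2$ over the edge vectors $e$ of $Q$. Maxima over empty sets are zero.

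\section{Duality and Rounding for Problem $\cP$}
\label{sec:dual}

The Lagrangian dual of $\cP$ is
\begin{equation}
\sup_{\lambda\succeq0}\ -\lambda^\top b+\sum_{i\in I}\min_{x_i\in X_i}\big(c_i^\top x_i+\lambda^\top H_ix_i\big).
\tag{$\cD$}
\end{equation}
Let $F_i(\lambda)$ be the face of $Q_i$ on which $c_i^\top x_i+\lambda^\top H_ix_i$ is minimal. An \emph{inner solution} at $\lambda$ is a choice of one vertex of each $F_i(\lambda)$. Let $\Plp$ be the linear program obtained from $\cP$ by replacing each $X_i$ with $Q_i$. If it is feasible, linear programming duality gives $J^\star_{\Plp}=J^\star_\cD$ \cite{Geoffrion}, and any optimizers $\xlp$ and $\lambda^\star$ satisfy
\begin{equation}
(\xlp)_i\in F_i(\lambda^\star)\quad\forall i\in I,\qquad
\sum_{i\in I}H_i^k(\xlp)_i=b_k\quad\text{whenever }\lambda^\star_k>0.
\label{eq:cs}
\end{equation}
Recovering a good inner solution is therefore a matter of rounding $\xlp$ to a vertex of its own face.

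\subsection{Granularity of a Subsystem}

\begin{Def}[stride and granularity]
\label{def:gran}
Let $Q\subset\R^n$ be a polytope and $H\in\R^{m\times n}$. The \emph{stride} $\sigma(H,Q)$ is the least $\sigma\ge0$ such that for every non-empty face $F$ and every row $k$ there is $u\in L_F$ with
\[
H^ku=\max_{x\in F}H^kx-\min_{x\in F}H^kx,\qquad \|Hu\|_2\le\sigma .
\]
A \emph{splitting} of $H$ is a finite family of matrices $(H_g)_{g\in\cG}$ with sum $H$. The \emph{granularity} is
\[
\ell(H,Q)=\inf_{\text{splittings}}\ \max_{e}\ \sum_{g:\,H_ge\ne0}\sigma(H_g,Q),
\]
where $e$ ranges over the edge vectors of $Q$. For problem $\cP$ we put $\ell=\max_{i\in I}\ell(H_i,Q_i)$.
\end{Def}

The stride measures how much the whole resource usage must change in order to drive \emph{one} resource across its range. A splitting lets each edge pay only for the parts of the model that it moves. The following estimates make $\ell$ explicit.

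\begin{Prop}[estimates of the granularity]
\label{prop:est}
\leavevmode
\begin{itemize}
\item[(a)] $\edge(H,Q)\le\ell(H,Q)\le\sigma(H,Q)\le\diam_2(HQ)$.
\item[(b)] If each row of $H$ takes at most $q$ values on the vertices of $Q$, then $\sigma(H,Q)\le(q-1)\edge(H,Q)$.
\item[(c)] If $Q\subseteq[0,1]^n$, then $\ell(H,Q)\le\max_e\sum_{j:\,e_j\neq0}\|H\mathbf e_j\|_2$, where $e$ ranges over the edge vectors.
\item[(d)] The granularity does not increase when $Q$ is replaced by a face, and
\[
\ell\Big([H_i]_{i\in I},\prod_{i\in I}Q_i\Big)\le\max_{i\in I}\ell(H_i,Q_i).
\]
\end{itemize}
\end{Prop}
\begin{proof}
See Appendix~\ref{app:est}.
\end{proof}

We call a subsystem \emph{on/off} if each $H_i^kx_i$ takes at most two values on $X_i$. These values may depend on $i$ and $k$, and the continuous and integer variables inside the subsystem may obey any constraints. By (a) and (b), an on/off subsystem has
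\begin{equation}
\ell(H_i,Q_i)=\edge(H_i,Q_i).
\label{eq:onoff}
\end{equation}

\subsection{A Dimension-Free Rounding Theorem}

For the algorithmic statement we access $Q$ through a \emph{face oracle}. Given a point $x\in Q$ with minimal face $F$, it returns a basis of $L_F$, the extreme values on $F$ of a given linear function, and the longest feasible step from $x$ in a given direction. For $Q=\prod_iQ_i$, the subsystems can answer these queries separately.

\begin{Theorem}[dimension-free rounding]
\label{thm:main}
Let $Q\subset\R^n$ be a polytope, $H\in\R^{m\times n}$, $c\in\R^n$ and $x\in Q$. The minimal face of $Q$ containing $x$ has a vertex $y$ with
\[
c^\top y\le c^\top x,\qquad H(y-x)\preceq400\,\ell(H,Q)\,\one .
\]
Moreover, suppose we are given a splitting $(H_g)_{g\in\cG}$, numbers $\omega_g\ge\sigma(H_g,Q)$, and $\bar\ell>0$ with $\sum_{g:\,H_ge\ne0}\omega_g\le\bar\ell$ for all edge vectors $e$. Then a deterministic algorithm finds such a vertex, with $\bar\ell$ in place of $\ell(H,Q)$. Its number of real arithmetic operations, symmetric eigendecompositions and oracle calls is polynomial in $n$, $m$ and $|\cG|$.
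\end{Theorem}
\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}

Stacking $H$ on top of $-H$ multiplies all strides by $\sqrt2$. Hence the vertex $y$ can also be chosen so that
\begin{equation}
c^\top y\le c^\top x,\qquad\|H(y-x)\|_\infty\le566\,\ell(H,Q).
\label{eq:two}
\end{equation}
For a cube, \eqref{eq:two} and Proposition~\ref{prop:est}(c) give back the Koml\'os theorem. For a product of $0/1$ polytopes with identity matrices $H_i$, \eqref{eq:onoff}, \eqref{eq:two} and Proposition~\ref{prop:est}(d) give the following.

\begin{Cor}[Shapley--Folkman theorem for binary polytopes]
\label{cor:SF}
Let $Q_i\subset\R^m$, $i\in I$, be polytopes with vertices in $\{0,1\}^m$, whose adjacent vertices differ in at most $\Delta$ coordinates. For any points $x_i\in Q_i$ there are vertices $y_i$ of $Q_i$ with
\[
\Big\|\sum_{i\in I}y_i-\sum_{i\in I}x_i\Big\|_\infty\le566\sqrt\Delta .
\]
\end{Cor}

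The right-hand side cannot be replaced by anything smaller than $\sqrt{\Delta/8}$ when $\Delta\ge2$ is a power of two; see Appendix~\ref{app:lower}. We now return to the dual.

\begin{Theorem}[inner solutions that nearly clear the resources]
\label{thm:inner}
Suppose $\Plp$ is feasible, let $\lambda^\star$ be any optimizer of $\cD$, and let $\ell^\star=\max_i\ell(H_i,F_i(\lambda^\star))$, so that $\ell^\star\le\ell$. There is an inner solution $y$ at $\lambda^\star$ with cost at most $J^\star_\cD$ such that
\[
\sum_{i\in I}H_i^ky_i\le b_k+566\,\ell^\star\quad\forall k,\qquad
\sum_{i\in I}H_i^ky_i\ge b_k-566\,\ell^\star\quad\text{whenever }\lambda_k^\star>0 .
\]
\end{Theorem}
\begin{proof}
Apply \eqref{eq:two} to the point $\xlp$ of $\prod_iF_i(\lambda^\star)$, and use \eqref{eq:cs} and Proposition~\ref{prop:est}(d).
\end{proof}

\begin{Remark}[markets for indivisible goods]
Let agent $i$ have quasi-linear utility with valuation $v_i$ on bundles in $\{0,1\}^m$. Take for $X_i$ the graph of $v_i$, with cost $-v_i$ and with the bundle as resource usage. Then $H_i$ maps $F_i(\lambda)$ bijectively onto the convex hull of the bundles demanded at prices $\lambda$. Suppose that the edges of these hulls change at most $\Delta$ goods, which is the near-substitutes condition of \cite{NV}. Then Theorem~\ref{thm:inner} gives prices at which every agent receives a most preferred bundle, while the excess demand for each good, and the excess supply of each good with a positive price, is at most $566\sqrt\Delta$.
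\end{Remark}

In \cite{VMGMM} \emph{every} inner solution is controlled, under a uniqueness assumption on the optimizers. Theorem~\ref{thm:inner} needs no uniqueness, but it selects one inner solution. Some selection is unavoidable.

\begin{Example}
Take $m-1$ subsystems $X_i=\{0,1\}$ with $c_i=-1$ and $H_i=\mathbf e_i+\mathbf e_m$, so that $\ell=\sqrt2$. Let $b_i=1/2$ for $i<m$ and $b_m=m/2$. The optimizers are unique: $\xlp=\one/2$ and $\lambda^\star=(1,\dots,1,0)$. Every binary vector is an inner solution at $\lambda^\star$, and the all-ones vector exceeds $b_m$ by $m/2-1$.
\end{Example}

\section{A Solution Method for $\cP$}
\label{sec:method}

\subsection{Dimension-Free Contraction of the Resources}

Let $\Plpb$ and $\overline\cD$ denote $\Plp$ and $\cD$ with $b$ replaced by
\begin{equation}
\bar b=b-\rho\one,\qquad\rho=400\,\ell .
\label{eq:rho}
\end{equation}
The method has two stages. We solve $\Plpb$, for instance by column generation, and we round its optimizer by Theorem~\ref{thm:main}. In computations $\ell$ is replaced by an explicit upper bound $\bar\ell$ from Proposition~\ref{prop:est}.

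\begin{Theorem}[feasibility]
\label{thm:feas}
If $\Plpb$ is feasible, then the method returns a feasible point $y$ of $\cP$ with cost at most $J^\star_{\Plpb}$. This point is an inner solution at every optimizer of $\overline\cD$.
\end{Theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} to $Q=\prod_iQ_i$, $H=[H_i]_{i\in I}$ and an optimizer $x$ of $\Plpb$. Proposition~\ref{prop:est}(d) gives $Hy\preceq\bar b+\rho\one=b$. The last claim follows from \eqref{eq:cs}, because $y$ is a vertex of the minimal face containing $x$.
\end{proof}

For the performance bound we use the Slater condition of \cite{VMGMM}.

\begin{As}[Slater point]
\label{as:slater}
There are $\zeta>0$ and $\hat x_i\in Q_i$ with $\sum_{i\in I}H_i\hat x_i\preceq\bar b-\zeta|I|\one$.
\end{As}

\begin{Theorem}[performance and duality gap]
\label{thm:perf}
Let $\gamma=\max_i(\max_{X_i}c_i^\top x_i-\min_{X_i}c_i^\top x_i)$. Under Assumption~\ref{as:slater}, the point $y$ returned by the method satisfies
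\[
J^\star_\cD\le J^\star_\cP\le\sum_{i\in I}c_i^\top y_i\le J^\star_\cD+\frac{400\,\ell}{\zeta}\,\gamma .
\]
\end{Theorem}
\begin{proof}
Put $\vartheta=\rho/(\rho+\zeta|I|)$. The point $(1-\vartheta)\xlp+\vartheta\hat x$ uses at most $b-\vartheta(\rho+\zeta|I|)\one=\bar b$. Its cost exceeds $J^\star_{\Plp}=J^\star_\cD$ by at most $\vartheta|I|\gamma\le\rho\gamma/\zeta$. Now apply Theorem~\ref{thm:feas} and weak duality.
\end{proof}

The corresponding bound in \cite{VMGMM} is $(m+mr/\zeta)\gamma$, where $r$ is the largest range of any $H_i^kx_i$. If $\ell$, $\gamma$ and $1/\zeta$ stay bounded and $J^\star_\cP$ grows linearly in $|I|$, then Theorem~\ref{thm:perf} gives a relative gap $O(1/|I|)$ uniformly in $m$, even when $m$ is much larger than $|I|$.

\subsection{Tightness of the Guarantees}

Fix $X\subseteq\{0,1\}^n$ with at least two points. Let $\Delta(X)$ be the largest number of coordinates in which two adjacent vertices of $\conv(X)$ differ. Consider all problems $\cP$ in which every $X_i$ equals $X$ and the columns of each $H_i$ are distinct unit vectors, so that each variable of a subsystem draws one unit of a different resource. Let $\rho^\star(X)$ be the infimum of the $\rho\ge0$ that are valid for all these problems. Here \emph{valid} means that whenever $\Plpb$ is feasible for $\bar b=b-\rho\one$, problem $\cP$ has a feasible point of cost at most $J^\star_{\Plpb}$. This definition places no restriction on the recovery method.

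\begin{Theorem}[optimal contraction and gap]
\label{thm:lower}
\leavevmode
\begin{itemize}
\item[(a)] For every such $X$,
\[
\tfrac18\sqrt{\Delta(X)}\le\rho^\star(X)\le400\sqrt{\Delta(X)} .
\]
\item[(b)] For every $\zeta\in(0,1/2]$ there are problems with on/off subsystems, $\gamma=1$ and arbitrarily large $\ell$ that satisfy Assumption~\ref{as:slater} and have $J^\star_\cP-J^\star_\cD\ge\ell/(6\zeta)$.
\end{itemize}
\end{Theorem}
\begin{proof}
See Appendix~\ref{app:lower}.
\end{proof}

\subsection{Further Discussion on the Guarantees}

For general polytopes, $\ell$ cannot be replaced by the edge length. A regular polygon inscribed in the unit circle has arbitrarily short edges, while its center stays far from all vertices. We do not know whether the replacement is possible for all $0/1$ polytopes with \emph{arbitrary} matrices $H$.

The constant $400$ has not been optimized, so \eqref{eq:rho} improves on the earlier contractions only for large $m$. The rounding stage needs a coordinator, its polynomial running time has high degree, and we make no claim about bit complexity.

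\section{Application Example: Charging Electric Vehicles over a Network}
\label{sec:example}

\subsection{Model}

We extend the charge-only model of \cite{VMGMM} to a network and to a non-uniform time grid. There are $N$ slots with durations $T_k\in\{1,\dots,T\}$. Vehicle $i$ draws power $P_i$ in slot $k$ if $u_i[k]=1$, and nothing otherwise. Its energy requirement and battery capacity bound the total charging time:
\begin{equation}
X_i=\Big\{u_i\in\{0,1\}^N\ :\ T_i^{\min}\le\sum_{k=1}^NT_k\,u_i[k]\le T_i^{\max}\Big\}.
\label{eq:EV}
\end{equation}
Excluding the slots in which the vehicle is absent selects a face, and so does not increase the granularity. For each of $M$ lines $j$ and each slot $k$, the flow $\sum_i\varphi_{ji}P_iu_i[k]$ has an upper and a lower limit, where $\varphi_i=(\varphi_{ji})_j$ is the vector of distribution factors of vehicle $i$. Thus $m=2NM$.

\subsection{Results}

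\begin{Prop}[contraction for vehicle charging]
\label{prop:EV}
The sets \eqref{eq:EV} have $\Delta(X_i)\le2T$. Consequently $\ell\le2\sqrt T\max_iP_i\|\varphi_i\|_2$.
\end{Prop}
\begin{proof}
See Appendix~\ref{app:EV}.
\end{proof}

In a radial network of depth $h$, the vector $\varphi_i$ is the indicator of a path with at most $h$ lines. Table~\ref{tab} compares the resulting guarantees. Ours depends neither on the horizon nor on the number of lines or vehicles.

\begin{table}[h]
\begin{tabular}{ll}
\toprule
Method & Order of the contraction\\
\midrule
Vujanic et al.\ \cite{VMGMM}, with their rank refinement & $NM$\\
Diameter bound, from \cite{GFL1,BDGL} & $\sqrt{Nh}$\\
Nguyen and Vohra \cite{NV}, for equal rates $P_i$ & $Th$\\
Theorem~\ref{thm:feas} & $\sqrt{Th}$\\
\bottomrule
\end{tabular}
\medskip
\caption{Worst-case guarantees on a radial network, in units of $\max_iP_i$.}
\label{tab}
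\end{table}

For one line and equal slots, the problem has assignment structure, and the rounding technique of \cite{ST} gives a much better constant. If discharging is allowed, each row takes three values and Proposition~\ref{prop:est}(b) applies with $q=3$. We have no horizon-free bound on the edges of that model when the batteries have conversion losses.

\section{Conclusion}
\label{sec:conclusion}

The contraction needed for primal recovery, and the duality gap under a Slater condition, are controlled by the granularity of a single subsystem. For on/off subsystems this is the Euclidean length of the longest edge, and for binary subsystems with unit usage the resulting order $\sqrt\Delta$ is exact. It remains to find a fast distributed implementation of the rounding stage, and to decide whether the edge length alone suffices for binary subsystems with arbitrary coupling matrices.

\appendix
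\numberwithin{equation}{section}
\section{Proofs}

\subsection{Proof of Proposition \ref{prop:est}}
\label{app:est}

(a) In Definition~\ref{def:gran} we may take for $u$ the difference of a maximizer and a minimizer of $H^k$ on $F$, so $\sigma\le\diam_2(HQ)$. The trivial splitting gives $\ell\le\sigma$. If $F$ is an edge with vector $e$ and $H_g^ke\neq0$, then the only admissible $u$ for this row is $e$ or $-e$. Hence $\sigma(H_g,Q)\ge\|H_ge\|_2$, and the triangle inequality gives $\edge(H,Q)\le\ell(H,Q)$.

(b) Every vertex of $F$ that does not maximize $H^k$ has a neighbor in $F$ with a larger value. So a minimizing vertex is joined to a maximizing one by a path of at most $q-1$ edges. Let $u$ be the sum of its edge vectors.

(c) Split $H$ into the matrices $H\mathbf e_j\mathbf e_j^\top$. By (a), their strides are at most $\|H\mathbf e_j\|_2$.

(d) The faces of a face of $Q$ are faces of $Q$. For the product, pad the matrices in splittings of the $H_i$ with zero columns. Their strides do not change, because the faces of a product are products of faces. Each edge vector of the product is an edge vector of one factor padded with zeros. \qed

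\subsection{Proof of Theorem \ref{thm:main}}
\label{app:main}

Since $Q$ has finitely many vertices, the first claim follows from the second by letting $\bar\ell$ decrease to $\ell(H,Q)$. Rescale the $H_g$ and $\omega_g$ so that $\bar\ell=200/201$, and then add $\omega_0=1/(201|\cG|)$ to every $\omega_g$. Now
\begin{equation}
\omega_g\ge\max\{\sigma(H_g,Q),\omega_0\},\qquad\sum_{g:\,H_ge\ne0}\omega_g\le1\quad\text{for every edge vector }e,
\label{eq:norm}
\end{equation}
and it suffices to increase each row by at most $397$. We fix the constants
\[
R=390,\qquad K=15000,\qquad\eta=1/52 .
\]
The algorithm moves a point through a decreasing chain of faces. Step 1 collects the geometric facts that we need, and Step 2 defines a potential. Step 3 shows that the discrete updates do not increase it. Step 4 finds a direction along which it does not increase up to second order, and Step 5 concludes.

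\textbf{Step 1: geometry of a face.} For a face $F$, let $\Pi_g$ be the orthogonal projector of $\R^m$ onto $E_g=H_gL_F$. Let $[\lo_{kg},\hi_{kg}]$ be the range of $H_g^kx$ on $F$, and put
\[
\theta_{kg}=(\Pi_g)_{kk},\qquad\Omega=\sum_g\omega_g\dim E_g=\sum_{k,g}\omega_g\theta_{kg}.
\]

\begin{Lem}
\label{lem:face}
We have $\Omega\le\dim F$. Moreover, for all $k$, $g$ and $u\in L_F$,
\[
|H_g^ku|\le\sqrt{\theta_{kg}}\,\|H_gu\|_2,\qquad\hi_{kg}-\lo_{kg}\le\omega_g\sqrt{\theta_{kg}} .
\]
\end{Lem}
\begin{proof}
Choose a basis of $L_F$ made of edge vectors. Then $\dim E_g$ is at most the number of basis vectors $e$ with $H_ge\ne0$. Multiplying by $\omega_g$, summing and using \eqref{eq:norm} gives $\Omega\le\dim F$. Next, $H_g^ku=(\Pi_g\mathbf e_k)^\top H_gu$ and $\|\Pi_g\mathbf e_k\|_2^2=\theta_{kg}$, which gives the second inequality. Applying it to the vector $u$ of Definition~\ref{def:gran} gives the third.
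\end{proof}

\begin{Lem}
\label{lem:count}
Let $f_{rg}$ be linear functionals on $E_g$, with $r$ in a finite set. There is a subspace of $L_F$ of codimension at most $\Omega/4$ on which
\[
\sum_r\Big(\sum_gf_{rg}(H_gu)\Big)^2\le4\sum_{r,g}\frac{f_{rg}(H_gu)^2}{\omega_g}.
\]
\end{Lem}
\begin{proof}
Let $E_g'$ be the quotient of $E_g$ by the common kernel of the $f_{rg}$. On $\bigoplus_gE_g'$ consider the quadratic forms $A(v)=\sum_r(\sum_gf_{rg}(v_g))^2$ and $B(v)=\sum_{r,g}f_{rg}(v_g)^2/\omega_g$. The form $B$ is positive definite and has an orthonormal basis in which each vector lies in a single summand. A basis vector $v\in E_g'$ has $A(v)=\omega_g$. So the trace of $A$ with respect to $B$ is at most $\Omega$, and at most $\Omega/4$ of its eigenvalues exceed $4$. Take the span of the other eigenvectors and pull it back to $L_F$.
\end{proof}

Define $\langle u,v\rangle_\omega=\sum_g(H_gu)^\top H_gv/\omega_g$, with seminorm $\|\cdot\|_\omega$. As long as the minimal face of the current point has a direction $u\neq0$ with $\|u\|_\omega=0$, move along $u$ or $-u$ to a smaller face without increasing the cost. This leaves $Hx$ unchanged. After at most $n$ moves we reach a point $x^0$ such that $\|\cdot\|_\omega$ is a norm on the direction space of its minimal face. By Lemma~\ref{lem:face}, every point $x$ of that face satisfies
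\begin{equation}
\|x-x^0\|_\omega^2\le\sum_{k,g}\omega_g\theta_{kg}\le n .
\label{eq:radius}
\end{equation}

\textbf{Step 2: the potential.} A \emph{state} consists of a face $F$, a point $x\in F$, and, for each row $k$, a set $S_k\subseteq\cG$ and a label \emph{waiting} or \emph{active}. Initially $x=x^0$, $F$ is its minimal face, all rows are waiting, and $S_k=\cG$. Indices are removed from $S_k$ only when row $k$ is active. When $g$ is removed, we record the value $\hat h_{kg}$ of $\hi_{kg}$ at that moment. Define
\begin{align*}
t_k&=\sum_{g\in S_k}\omega_g\theta_{kg},\qquad
s_k=t_k+4\sum_{g\in S_k}\frac{(\hi_{kg}-H_g^kx)(H_g^kx-\lo_{kg})}{\omega_g},\\
\beta_k&=R+H^kx^0-\sum_{g\in S_k}H_g^kx-\sum_{g\notin S_k}\hat h_{kg},\qquad
w_k=\frac{5K^3s_k}{\beta_k^6}.
\end{align*}
By Lemma~\ref{lem:face}, and because the faces only shrink,
\begin{equation}
t_k\le s_k\le2t_k,\qquad H^k(x-x^0)\le R-\beta_k .
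\label{eq:basic}
\end{equation}
We will maintain the invariant
\begin{equation}
\beta_k=R\ \text{ for waiting rows},\qquad\beta_k>0\ \text{ and }\ Kt_k\le2\beta_k^2\ \text{ for active rows}.
\label{eq:inv}
\end{equation}

Let $\cZ$ be the space of tuples $Z=(Z_g)_{g\in\cG}$ of symmetric $m\times m$ matrices such that the range of $Z_g$ lies in $E_g$. Its inner product is $\langle Z,Z'\rangle=\sum_g\omega_g\tr(Z_gZ_g')$. Let $\Pi=(\Pi_g)_g$. Let $V_k\in\cZ$ have components $\Pi_g\mathbf e_k\mathbf e_k^\top\Pi_g$ for $g\in S_k$ and $0$ otherwise. Then
\begin{equation}
\begin{gathered}
\langle\Pi,Z\rangle=\sum_g\omega_g\tr Z_g,\qquad\langle V_k,Z\rangle=\sum_{g\in S_k}\omega_g(Z_g)_{kk},\\
\|\Pi\|^2=\Omega,\qquad\langle V_k,\Pi\rangle=t_k,\qquad\|V_k\|^2=\sum_{g\in S_k}\omega_g\theta_{kg}^2 .
\end{gathered}
\label{eq:ids}
\end{equation}
Define positive semidefinite operators $\cA$, $\cB$ and $\cW=\cA+\cB$ on $\cZ$ by
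\[
\langle Z,\cA Z\rangle=\sum_{k\text{ active}}w_k\langle V_k,Z\rangle^2,\qquad
\langle Z,\cB Z\rangle=\frac14\sum_{k\text{ waiting}}\sum_g\omega_g(Z_g^2)_{kk}.
\]
Note that $\|\cB\|\le1/4$. The potential is
\begin{equation}
\Phi=\sup_{Z\in\cZ}\ \big\{2\langle\Pi,Z\rangle-\|Z\|^2+\langle Z,\cW Z\rangle\big\}.
\label{eq:Phi}
\end{equation}
Initially $\cA=0$, so $\Phi\le4\Omega/3\le4n/3$. Put $\varepsilon=\omega_0/(2n)$.

\begin{Lem}
\label{lem:gap}
The supremum in \eqref{eq:Phi} may be restricted to tuples of positive semidefinite matrices. If $\Phi\le2n$, then $\|\cW\|\le1-\varepsilon$ and $\Phi=\langle\Pi,(1-\cW)^{-1}\Pi\rangle$.
\end{Lem}
\begin{proof}
Replace each $Z_g$ by $|Z_g|=(Z_g^2)^{1/2}$. This preserves $\|Z\|$ and $\langle Z,\cB Z\rangle$. Since $|(Z_g)_{kk}|\le|Z_g|_{kk}$, it decreases neither $\langle\Pi,Z\rangle$ nor $\langle Z,\cA Z\rangle$. This proves the first claim.

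The second claim is trivial if $\cZ=\{0\}$. Otherwise the same replacement yields a positive semidefinite tuple with $\|Z\|=1$ and $\langle Z,\cW Z\rangle=\|\cW\|$. It satisfies $\langle\Pi,Z\rangle^2\ge\sum_g\omega_g^2\tr(Z_g^2)\ge\omega_0$. Testing \eqref{eq:Phi} on the multiples of $Z$ shows that $\|\cW\|<1$ and $\omega_0/(1-\|\cW\|)\le\Phi\le2n$. The formula for $\Phi$ follows by maximizing the concave quadratic in \eqref{eq:Phi}.
\end{proof}

\textbf{Step 3: discrete updates.}

\begin{Lem}
\label{lem:updates}
Each of the following updates preserves \eqref{eq:inv} and does not increase $\Phi$:
\begin{itemize}
\item[(i)] replacing $F$ by a smaller face that contains $x$;
\item[(ii)] activating a waiting row with $t_k\le5$;
\item[(iii)] removing from $S_k$, for an active row $k$, an index $g$ with $\theta_{kg}>\eta t_k$.
\end{itemize}
\end{Lem}
\begin{proof}
(i) The spaces $E_g$ and the intervals $[\lo_{kg},\hi_{kg}]$ shrink. Hence $\theta_{kg}$, $t_k$, $s_k$ and $w_k$ do not increase, while $\beta_k$ is unchanged. By the first line of \eqref{eq:ids}, the expression maximized in \eqref{eq:Phi} depends on $F$ only through the weights $w_k$. Its domain $\cZ$ shrinks.

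(ii) The invariant holds because $5K\le2R^2$. Since $(Z_g)_{kk}=(\Pi_g\mathbf e_k)^\top Z_g\mathbf e_k$, the Cauchy--Schwarz inequality gives
\[
\langle V_k,Z\rangle^2\le t_k\sum_g\omega_g(Z_g^2)_{kk}.
\]
Also $w_kt_k\le250(K/R^2)^3\le1/4$. So the term that enters $\cA$ is at most the term that leaves $\cB$.

(iii) Here $t_k>0$. Let $z=\omega_g\theta_{kg}/t_k\in(0,1]$. The removal multiplies $t_k$ by $1-z$, and it multiplies $s_k$ by at most $1-z/2$. It decreases $\beta_k$ by
\[
\hi_{kg}-H_g^kx\le\omega_g\sqrt{\theta_{kg}}=\frac{zt_k}{\sqrt{\theta_{kg}}}\le z\sqrt{\frac{t_k}{\eta}}\le z\beta_k\sqrt{\frac2{K\eta}}\le\frac{z\beta_k}{12},
\]
because $K\eta\ge288$. The inequality $(1-z/12)^2\ge1-z$ preserves \eqref{eq:inv}, and $(1-z/12)^6\ge1-z/2$ shows that $w_k$ does not increase. For a positive semidefinite tuple $Z$, the sum $\langle V_k,Z\rangle$ has non-negative terms and loses one of them. By Lemma~\ref{lem:gap}, $\Phi$ does not increase.
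\end{proof}

Call a state \emph{regular} if none of these updates applies. In a regular state $x$ is in the relative interior of $F$, waiting rows have $t_k>5$, and active rows have $\theta_{kg}\le\eta t_k$ for all $g\in S_k$.

\textbf{Step 4: a good direction.}

\begin{Lem}
\label{lem:dir}
There is an absolute constant $C\ge4$ with the following property. Consider a regular state that satisfies \eqref{eq:inv}, $\Phi\le2n$ and $\dim F\ge8$. Then there is $u\in L_F$ with $\|u\|_\omega=1$ and $\langle u,x-x^0\rangle_\omega=0$ such that, whenever $|\tau|\le\varepsilon/(C\sqrt n)$ and $x+\tau u\in F$, replacing $x$ by $x+\tau u$ preserves \eqref{eq:inv} and multiplies $\Phi$ by at most $1+C(\sqrt n\,|\tau|/\varepsilon)^3$.
\end{Lem}
\begin{proof}
The face, the labels and the sets $S_k$ stay fixed. An active row with $t_k=0$ has $V_k=0$, and its $s_k$ and $\beta_k$ are constant on $F$, so we ignore it. For the other active rows and $g\in S_k$, define the following functions of $u\in L_F$:
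\[
\alpha_{kg}=\frac{4(\hi_{kg}+\lo_{kg}-2H_g^kx)}{\omega_gs_k}H_g^ku,\qquad
\delta_{kg}=\frac{H_g^ku}{\beta_k},\qquad
\nu_k=\sum_{g\in S_k}\frac{(H_g^ku)^2}{\omega_gs_k}.
\]
Let $\alpha_k=\sum_{g\in S_k}\alpha_{kg}$ and $\delta_k=\sum_{g\in S_k}\delta_{kg}$. The move multiplies $s_k$ by $1+\tau\alpha_k-4\tau^2\nu_k$ and $\beta_k$ by $1-\tau\delta_k$. Hence it multiplies $w_k$ by
\begin{equation}
\frac{1+\tau\alpha_k-4\tau^2\nu_k}{(1-\tau\delta_k)^6}
=1+\tau(\alpha_k+6\delta_k)+\tau^2(21\delta_k^2+6\alpha_k\delta_k-4\nu_k)+\cdots .
\label{eq:taylor}
\end{equation}
Let $\cA_1$ and $\cA_2$ be obtained from $\cA$ by multiplying each $w_k$ by the coefficient of $\tau$ and of $\tau^2$, respectively. Note that $\cA_1$ is linear in $u$. Put
\[
Z^\star=(1-\cW)^{-1}\Pi,\qquad\mu_k=w_k\langle V_k,Z^\star\rangle^2 .
\]
Call an active row \emph{critical} if $Kt_k\ge\beta_k^2$. By Lemma~\ref{lem:face}, $|\hi_{kg}+\lo_{kg}-2H_g^kx|\le\omega_g\sqrt{\theta_{kg}}$, and regularity gives $\theta_{kg}\le\eta s_k$. A non-critical row has $\beta_k^2>Ks_k/2$. Therefore
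\begin{equation}
\sum_{g\in S_k}\frac{\alpha_{kg}^2}{\omega_g}\le16\eta\,\nu_k,\qquad
\sum_{g\in S_k}\frac{\delta_{kg}^2}{\omega_g}\le\frac2K\nu_k\quad\text{if $k$ is not critical}.
\label{eq:diag}
\end{equation}

\emph{Choice of $u$.} By \eqref{eq:ids} and Lemma~\ref{lem:gap},
\begin{equation}
\sum_{k\text{ active}}w_kt_k^2=\langle\Pi,\cA\Pi\rangle\le\Omega .
\label{eq:mass}
\end{equation}
We impose five groups of homogeneous linear conditions on $u\in L_F$.
\begin{enumerate}
\item $H^ku=0$ for every waiting row. These rows have $t_k>5$ and $\sum_kt_k\le\Omega$, so there are at most $\Omega/5$ of them.
\item $\delta_k=0$ for every critical row. These rows have $w_kt_k^2\ge5(Kt_k/\beta_k^2)^3\ge5$, so by \eqref{eq:mass} there are at most $\Omega/5$ of them.
\item $\cA_1Z^\star$ is orthogonal to all eigenvectors of $\cW$ with eigenvalue above $1/2$. Regularity and \eqref{eq:ids} give $\|V_k\|^2\le\eta t_k^2$, so $\tr\cA\le\eta\Omega$ by \eqref{eq:mass}. Since $\|\cB\|\le1/4$, the number of these eigenvalues is at most the number of eigenvalues of $\cA$ above $1/4$. This is at most $4\eta\Omega=\Omega/13$.
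\item $\langle Z^\star,\cA_1Z^\star\rangle=0$ and $\langle u,x-x^0\rangle_\omega=0$.
\item $u$ lies in the subspace of Lemma~\ref{lem:count} for the functionals $\sqrt{3\mu_k}\,\alpha_{kg}$ of all active rows together with the functionals $\sqrt{318\mu_k}\,\delta_{kg}$ of the non-critical ones, taken to be zero for $g\notin S_k$. This amounts to at most $\Omega/4$ conditions.
\end{enumerate}
As $\Omega\le\dim F$ and $\dim F\ge8$, the number of conditions is at most $0.73\dim F+2<\dim F$. So there is a solution with $\|u\|_\omega=1$. Conditions (2) and (5), together with \eqref{eq:diag}, give
\begin{equation}
\sum_k\mu_k(3\alpha_k^2+318\delta_k^2)\le4\Big(48\eta+\frac{636}K\Big)\sum_k\mu_k\nu_k\le4\sum_k\mu_k\nu_k .
\label{eq:curv}
\end{equation}

\emph{The invariant.} Lemma~\ref{lem:face} and regularity give $\nu_k\le\eta\|u\|_\omega^2=\eta$. Only indices with $E_g\ne\{0\}$ contribute to $\alpha_k$ and $\delta_k$, and their weights $\omega_g$ sum to at most $\Omega\le n$. So the Cauchy--Schwarz inequality, \eqref{eq:diag} and condition (2) give $|\alpha_k|,|\delta_k|\le\sqrt n$. The move leaves every $t_k$ unchanged, and it leaves $\beta_k$ unchanged for waiting and critical rows. Any other row has $Kt_k<\beta_k^2$, and its $\beta_k$ is multiplied by at least $3/4$. Hence \eqref{eq:inv} is preserved.

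\emph{The potential.} All constants implied by $O(\cdot)$ are absolute. By the bounds just obtained, the remainder in \eqref{eq:taylor} is $O((\sqrt n|\tau|)^3)$. Multiplying each $w_k$ by a number of modulus at most $r$ turns $\cA$ into an operator of norm at most $r\|\cA\|\le r$. So the new operator $\cW_\tau$ satisfies
\[
\cW_\tau-\cW=\tau\cA_1+\tau^2\cA_2+O\big((\sqrt n|\tau|)^3\big),\qquad\|\cA_1\|=O(\sqrt n),\quad\|\cA_2\|=O(n).
\]
Let $\mathcal T=(1-\cW)^{-1/2}$, so that $\|\mathcal T\Pi\|^2=\Phi$ and $\|\mathcal T\|^2\le1/\varepsilon$. The operator $\mathcal E=\mathcal T(\cW_\tau-\cW)\mathcal T$ has norm $O(\sqrt n|\tau|/\varepsilon)$, which is at most $1/2$ if $C$ is large. The new potential is then $\sum_{j\ge0}\langle\mathcal T\Pi,\mathcal E^j\mathcal T\Pi\rangle$, which equals
\begin{multline*}
\Phi+\tau\langle Z^\star,\cA_1Z^\star\rangle
+\tau^2\Big(\langle Z^\star,\cA_2Z^\star\rangle+\langle\cA_1Z^\star,(1-\cW)^{-1}\cA_1Z^\star\rangle\Big)\\
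+O\big(\Phi\cdot(\sqrt n|\tau|/\varepsilon)^3\big).
\end{multline*}
The linear term vanishes by condition (4). The map $(r_k)_k\mapsto\sum_kr_k\sqrt{w_k}\,V_k$ has squared norm $\|\cA\|\le1$, and it sends $r_k=\sqrt{w_k}(\alpha_k+6\delta_k)\langle V_k,Z^\star\rangle$ to $\cA_1Z^\star$. With condition (3), this gives
\[
\langle\cA_1Z^\star,(1-\cW)^{-1}\cA_1Z^\star\rangle\le2\|\cA_1Z^\star\|^2\le2\sum_k\mu_k(\alpha_k+6\delta_k)^2 .
\]
The coefficient of $\tau^2$ is therefore at most
\[
\sum_k\mu_k\big(2\alpha_k^2+30\alpha_k\delta_k+93\delta_k^2-4\nu_k\big)\le\sum_k\mu_k\big(3\alpha_k^2+318\delta_k^2-4\nu_k\big),
\]
which is non-positive by \eqref{eq:curv}.
\end{proof}

\textbf{Step 5: the algorithm.} Let $\tau_0=\varepsilon^3/(4Cn^{5/2})$. Repeat the following.
\begin{itemize}
\item Apply the updates of Lemma~\ref{lem:updates} until the state is regular. Stop if $\dim F\le7$.
\item Take $u$ from Lemma~\ref{lem:dir}, with its sign chosen so that $c^\top u\le0$. Replace $x$ by $x+\tau u$, where $\tau$ is the largest number in $(0,\tau_0]$ with $x+\tau u\in F$.
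\end{itemize}
A move of length $\tau$ increases $\|x-x^0\|_\omega^2$ by exactly $\tau^2$. By \eqref{eq:radius}, the moves made up to any time satisfy $\sum\tau^2\le n$. By induction, the potential therefore stays below
\[
\frac{4n}3\exp\Big(\frac{Cn^{3/2}}{\varepsilon^3}\,\tau_0\sum\tau^2\Big)\le\frac{4n}3\,e^{1/4}<2n ,
\]
so Lemma~\ref{lem:dir} applies at every move and \eqref{eq:inv} holds throughout. There are at most $n/\tau_0^2$ moves of length $\tau_0$. Each shorter move reaches a smaller face, so there are at most $n$ of those.

When the loop stops, \eqref{eq:basic} and \eqref{eq:inv} give $H(x-x^0)\preceq390\,\one$. At most seven further line moves, none of which increases the cost, lead to a vertex $y$ of $F$. By Lemma~\ref{lem:face},
\[
H^k(y-x)\le\sum_g\omega_g\sqrt{\theta_{kg}}\le\Omega\le7 .
\]
Every row has thus increased by at most $397$, and the cost has not increased. Finally, $1/\tau_0$ is polynomial in $n$ and $|\cG|$, there are at most $m(|\cG|+1)$ updates of types (ii) and (iii), and each direction is found by linear algebra in dimension at most $n+m^2|\cG|$. \qed

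\subsection{Proof of Theorem \ref{thm:lower}}
\label{app:lower}

For a power of two $r$, let $U$ be an $r\times r$ Hadamard matrix, with columns $U_i$. Every $\xi\in\{-1,1\}^r$ has $\|U\xi\|_2=r$, and hence
\begin{equation}
\|U\xi\|_\infty\ge\sqrt r .
\label{eq:had}
\end{equation}

(a) The upper bound follows from Theorem~\ref{thm:feas} and \eqref{eq:onoff}. For the lower bound, take an edge with midpoint $z$ whose vector $e$ has $\Delta=\Delta(X)$ non-zero entries. Orient $e$ so that at least $\Delta/2$ entries equal $1$. Select $r$ of these coordinates, where $r\ge\Delta/4$ is a power of two.

We use $r$ copies of $X$ and $2r$ shared resources, indexed by pairs $(k,\pm1)$. The $k$-th selected variable of subsystem $i$ draws on resource $(k,U_{ki})$. Each remaining variable draws on a private resource. Let $b=\sum_iH_iz+\rho\one$, so that $(z,\dots,z)$ is feasible for $\Plpb$. Let $c_i=\kappa c_0-e$, where $c_0$ is minimized over $\conv(X)$ exactly on the chosen edge.

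For large $\kappa$, any point of $X^r$ that costs no more than $(z,\dots,z)$ has the form $x_i=z+\xi_ie/2$ with $\xi\in\{-1,1\}^r$ and $\sum_i\xi_i\ge0$. Its use of resource $(k,\pm1)$ exceeds that of $(z,\dots,z)$ by
\[
\frac14\Big(\sum_i\xi_i\pm(U\xi)_k\Big).
\]
By \eqref{eq:had}, one of these numbers is at least $\sqrt r/4\ge\sqrt\Delta/8$. So no $\rho<\sqrt\Delta/8$ is valid.

(b) Take $r$ subsystems $\{0,1\}$ with zero cost and $H_i=\binom{U_i}{-U_i}$, and let $b=\frac12\sum_{i\le r}H_i$. By \eqref{eq:had}, every choice for these subsystems exceeds some entry of $b$ by at least $\sqrt r/2$. Add $p$ subsystems $\{0,1\}$ with cost $1$ and column $-2\zeta\one$. Then $\ell=\sqrt{2r}$, $\gamma=1$ and $J^\star_\cD=0$. For large $p$, Assumption~\ref{as:slater} holds at the point that equals $1/2$ on the first group and $1$ on the second. A feasible point must switch on at least $\sqrt r/(4\zeta)\ge\ell/(6\zeta)$ subsystems of the second group. \qed

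The segments with endpoints $\frac12\one\pm\frac12\binom{U_i}{-U_i}$ are $0/1$ polytopes with $\Delta=2r$. By \eqref{eq:had}, the sum of their midpoints is at $\ell_\infty$ distance at least $\sqrt{\Delta/8}$ from every sum of endpoints. This proves the claim made after Corollary~\ref{cor:SF}.

\subsection{Proof of Proposition \ref{prop:EV}}
\label{app:EV}

We use the classical partial-sum argument for a single integer equation. Let $u$ and $u'$ be adjacent vertices that differ in $r$ slots. Consider the $r$ non-zero terms $T_k(u[k]-u'[k])$. We may assume that their sum $d$ is non-negative.

No non-empty proper subset of the terms has its sum in $[0,d]$. Otherwise, exchanging $u$ and $u'$ on those slots would give two other feasible schedules with the same midpoint, contradicting adjacency. If $d\ge T$, any single positive term lies in $[0,d]$, so $r=1$.

If $d<T$, order the terms as follows. Take a negative term whenever the current partial sum is positive and a negative term remains, and take a positive term otherwise. This is possible because $d\ge0$, and all partial sums are integers in $(-T,T]$. The sums of the first $0,1,\dots,r-1$ terms are distinct, since a repetition would give a non-empty proper subset with sum zero. Hence $r\le2T$.

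The subsystems are on/off, and each changed slot contributes $2P_i^2\|\varphi_i\|_2^2$ to $\|H_ie\|_2^2$. The bound on $\ell$ follows from \eqref{eq:onoff}. \qed

\end{document}
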